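# Emergence of Conformal Symmetry in Scaling Limits of Quantum Spin Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gapless quantum spin chains with linear dispersion are expected to become conformal field theories at large scales. Existing proofs need an exact solution or a small parameter. We derive the Virasoro algebra from reflection positivity instead. Every reflection positive chain satisfies a lattice energy inequality, which yields scaling limits of its energy density, its energy current and its dynamics. Along almost all scales, every such limit with linear dispersion contains two commuting Virasoro fields. Their difference is the energy current, their sum generates the time evolution, and their central charges obey the Friedan–Qiu–Shenker restriction. We assume neither integrability, weak coupling, scale invariance nor Lorentz invariance.

## 1 Introduction

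A limit theory can have far more symmetry than the systems that approximate it. The standard example is a critical quantum spin chain. Its only continuous spacetime symmetry is the time evolution, yet its long-distance behavior is believed to be governed by two copies of the Virasoro algebra [BPZ84]. The classification of one-dimensional quantum critical points by a central charge [FQS86] rests on this belief.

Van Luijk, Stottmeister and Werner [LSW23] gave general criteria for the convergence of dynamics in a limit of theories. They applied them to scaling limits of free lattice fermions and discussed how conformal symmetry is recovered from the lattice. For an interacting chain, two things are missing. There are no a priori bounds from which to construct a limit. And without a solution of the model, it is unclear why the limit should have any additional symmetry.

We address both points for *reflection positive* chains. This class contains the Heisenberg antiferromagnets of every spin and the quantum Ising, Potts, clock and Blume–Capel chains. A generic member has no known exact solution. Informally, the result is the following.

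**Theorem A** (cf. Propositions 2, 6, 8 and Theorems 15, 16). *Consider a reflection positive chain in an ergodic ground state, and rescale space and time by a factor $N\to\infty$.*

1. *Every sequence of scales has a subsequence along which the energy density $h$ and the energy current $J$ converge to local Wightman fields. The dynamics converges as well.*

*There is a set of scales of logarithmic density one along which every limit with linear dispersion has these further properties:*

2. *$J=T_+-T_-$, where $T_+$ and $T_-$ are commuting Virasoro fields on each line $x=\mathrm{const}$.*
3. *Their correlation functions are those of the conformal vacuum, with central charges in*
$$\mathcal C=\Big\{1-\tfrac{6}{m(m+1)}:m=2,3,\dots\Big\}\cup[1,\infty).$$
*If the limit vacuum is degenerate, they are a mixture of such correlation functions.*
4. *$T_++T_-$ generates the time evolution. Other local observables that survive the limit with linear dispersion have local commutators with $T_\pm$. If one of them is not constant, then $T_\pm$ are not both zero.*

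Linear dispersion means that the excitations created by $h$ have energy at least $u|k|$ at momentum $k$, for some $u>0$. This condition on a two-point function expresses that the dynamical exponent is one. It is a hypothesis, and we do not verify it for individual models. We also do not compute the central charges or show that the limit is independent of the subsequence.

The proof has two main ingredients. The first is Hölder's inequality for transfer operators in the spatial direction, which shows that a slow modulation of the couplings costs little energy. The second is a degree count in the continuum. The obstruction to separating right and left movers is a polynomial that vanishes to higher order than its degree permits.

Section 2 proves the energy inequality, and Section 3 uses it to construct scaling limits. Section 4 separates right and left movers, and Section 5 derives the Virasoro algebra. Section 6 treats other observables, the Koo–Saleur formula and concrete models. Earlier work is discussed in Section 7. The appendix collects the microlocal facts we need.

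## 2 An energy inequality on the lattice

A *chain* is given by the translates $h_x$, $x\in\mathbb Z$, of a local Hermitian element of $\bigotimes_{\mathbb Z}M_d(\mathbb C)$. We normalize $h_x$ so that its minimal expectation in translation invariant states is zero. We write $h(f)=\sum_xf_xh_x$ and $(\nabla f)_x=f_{x+1}-f_x$.

**Definition 1.** A chain satisfies an **energy inequality** if there is a constant $\kappa$ such that
$$h(g^2)\ \ge\ -\kappa\sum_x(\nabla g)_x^2\tag{1}$$
for all finitely supported $g\ge0$. It is **reflection positive** if
$$h_x=A_x-\tfrac12(I_{x-1}+I_x)-e_0,\qquad I_x=\sum_{a=1}^rB^a_x\,\overline{B^a}_{x+1}.\tag{2}$$
Here $A$ is real symmetric, $I_x$ is Hermitian, the bar denotes entrywise complex conjugation, and $e_0$ is the normalizing constant.

**Proposition 2.** *Every reflection positive chain satisfies (1) with $\kappa=\|I_0\|/2$.*

*Proof.* On a ring of even length $L$, put
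$$H[g]=\sum_xg_x^2A_x-\sum_xg_xg_{x+1}I_x .$$
Expand $\operatorname{tr}e^{-\beta H[g]}$ in a Dyson series in the bond terms. Each bond then carries a finite set $\xi$ of times in $(0,\beta)$, with a label $a$ attached to each time. Let $X$ be the space of these labeled sets, with Lebesgue measure on the ordered times.

For a number $\gamma\ge0$, define a kernel $M_\gamma(\xi,\eta)$ on $X$ as follows. Insert $\gamma\overline{B^a}$ at the points of $\xi$ and $\gamma B^a$ at the points of $\eta$ into the one-site evolution $e^{-\beta\gamma^2A}$, in time order, and take the trace. The terms of the Dyson series factorize over the sites, so
$$\operatorname{tr}e^{-\beta H[g]}=\operatorname{Tr}\,(M_{g_1}\cdots M_{g_L}).$$

The operator $M_\gamma$ is Hilbert–Schmidt on $L^2(X)$, because its kernel is bounded by $C^{1+|\xi|+|\eta|}$ and the $n$-point sets have measure $(r\beta)^n/n!$. It is self-adjoint, because complex conjugation exchanges $B^a$ and $\overline{B^a}$. Hölder's inequality for Schatten norms therefore gives
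$$\operatorname{tr}e^{-\beta H[g]}\le\prod_x\big(\operatorname{Tr}M_{g_x}^L\big)^{1/L}=\prod_x\big(\operatorname{tr}e^{-\beta g_x^2H[1]}\big)^{1/L}.$$
Let $\beta\to\infty$, and then $L\to\infty$ with $g$ fixed. This yields $H[g]\ge e_0\sum_xg_x^2$. Finally,
$$h(g^2)=H[g]-e_0\sum_xg_x^2-\tfrac12\sum_x(\nabla g)_x^2\,I_x.\qquad\square$$

From now on we use only (1). Fix an ergodic state $\varphi$ with $\varphi(h_x)=0$. Such states exist and are ground states of the dynamics $\tau_t$ [BR97, Sec. 6.2.7]. We work in the GNS representation $(\mathcal H_0,\Omega_0)$, with Hamiltonian $H_0\ge0$.

**Lemma 3.** *If $f$ is real and finitely supported and $b\ge2\|f\|_\infty$, then*
$$\pm h(f)\le bH_0+\frac{\kappa}{2b}\sum_x(\nabla f)_x^2.$$

*Proof.* Let $\chi_R$ equal $1$ on $[-R,R]$ and decrease linearly to $0$ at $\pm2R$. By (1), $X_R=h(\chi_R^2)+2\kappa/R$ is positive. For a local unitary $W$, the expectation $\varphi(WX_RW^*)$ is bounded in $R$. Hence
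$$|\varphi(WX_R)|^2\le\varphi(X_R)\,\varphi(WX_RW^*)\to0.$$
Local unitaries span the local algebra. So for every local $B$,
$$\varphi\big(B^*h(\chi_R^2)B\big)=\varphi\big(B^*[h(\chi_R^2),B]\big)+o(1)\to\langle B\Omega_0,H_0B\Omega_0\rangle .$$
Apply (1) to $g^2=b\chi_R^2\pm f$, for which $\sum(\nabla g)^2\le(2b)^{-1}\sum(\nabla f)^2+O(1/R)$. The claim follows because the vectors $B\Omega_0$ form a core for $H_0$. $\square$

## 3 Scaling limits and their dynamics

The energy current $J_x$ is $i\sum_{z\le x<z'}[h_z,h_{z'}]$ with its expectation subtracted. It satisfies $\dot h_x=J_{x-1}-J_x$. For $a\in\{h,J\}$, a real scale $N\ge1$ and $F\in\mathcal S(\mathbb R^2)$, set
$$a_N(F)=\sum_x\int F(t/N,x/N)\,\tau_t(a_x)\,dt.\tag{3}$$
This is the normalization of a field of dimension two.

**Lemma 4.** *Let $K=1+NH_0$. For each $m\ge0$ there is a Schwartz seminorm $p_m$, independent of $N$, such that $\|K^ma_N(F)K^{-m-1}\|\le p_m(F)$.*

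*Proof.* Put $|f|_N=\|f\|_\infty+(N\sum(\nabla f)^2)^{1/2}$. Lemma 3 with $b=2|f|_N$ gives
$$\pm Nh(f)\le C|f|_N\,K,\tag{4}$$
and this extends to summable $f$. With $f^s_x=F(s,x/N)$ we have
$$h_N(F)=\int e^{isK}Nh(f^s)e^{-isK}ds,\qquad|f^s|_N\le\|F(s,\cdot)\|_\infty+\|\partial_xF(s,\cdot)\|_2.$$
So $\|K^{-1/2}h_N(F)K^{-1/2}\|$ is bounded by a seminorm of $F$.

For the current, put $G^s_x=N^{-1}\sum_{z<x}f^s_z$. The continuity equation and an integration by parts give the strong limit
$$J_N(F)=-\lim_{R\to\infty}\int e^{isK}Nh(\chi_R\,\partial_sG^s)e^{-isK}ds.$$
Indeed, the error term involves only the average of $J_x$ over $[R,2R)$ and rapidly decreasing tails. That average tends strongly to zero by ergodicity. By (4), the same form bound holds for $J_N(F)$.

Now $[K,a_N(F)]=ia_N(\partial_tF)$. If $\Pi_n$ is the spectral projection of $K$ for $[n,n+1)$, repeated commutators give
$$\|\Pi_na_N(F)\Pi_l\|\le p'_r(F)\sqrt{nl}\,(1+|n-l|)^{-r}$$
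for every $r$. Schur's test finishes the proof. $\square$

The correlation functions $\varphi(a^1_N(F_1)\cdots a^n_N(F_n))$ are thus equicontinuous. Every sequence $N\to\infty$ has a subsequence along which all of them converge.

**Definition 5.** A **scaling limit** is the theory obtained from such a limit by Wightman reconstruction [SW64].

It consists of a Hilbert space $\mathcal K$, a cyclic vector $\Omega$, and Hermitian fields $h,J$ on the Wightman domain $\mathcal D$. The fields are covariant under translations $e^{i(tH-xP)}$. We write $y=(t,x)$, $q=(\omega,k)$ and $\langle\,\cdot\,\rangle=\langle\Omega,\,\cdot\,\Omega\rangle$, and we let $E$ be the spectral measure of $(H,P)$. A *local polynomial* is a polynomial in fields smeared with compactly supported functions. We do not assume that $\Omega$ is the only invariant vector.

Every scaling limit has the following properties, where $v$ is a Lieb–Robinson velocity.

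- **(W1)** $H\ge0$, and the fields commute for $|x-x'|>v|t-t'|$.
- **(W2)** $\partial_th+\partial_xJ=0$, and $\int[h(t,x),B]\,dx=[H,B]$ for local polynomials $B$.
- **(W3)** $\|a(F)\xi\|\le p_0(F)\|(1+H)\xi\|$, and
$$|\langle\xi,h(\alpha\otimes f)\eta\rangle|\le C_f\|\alpha\|_1\,\|(1+H)^{1/2}\xi\|\,\|(1+H)^{1/2}\eta\|.$$
- **(W4)** Each correlation function of the fields $\lambda^2a(\lambda y)$ is bounded in $\mathcal S'$, uniformly in $\lambda>0$.

The commutator identities in (W1) and (W2) hold on the lattice up to exponentially small errors, by the Lieb–Robinson bound [BR97, Sec. 6.2.1]. Property (W3) follows from Lemma 4 and (4). Property (W4) holds because the dilated theory is the limit along the scales $\lambda N$.

To compare the dynamics, we use the soft inductive limits of [LSW23]. For a polynomial $B$ in the fields, let $B_N$ be its lattice counterpart. Choose polynomials $B^{(n)}$ such that the vectors $B^{(n)}\Omega$ form an orthonormal basis. The vectors $B^{(n)}_N\Omega_0$ are then asymptotically orthonormal. Using a slowly growing number of them, we obtain finite rank contractions $\iota_N:\mathcal K\to\mathcal H_0$ with
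$$\|\iota_NB\Omega-B_N\Omega_0\|\to0\quad\text{for all }B.$$
The maps $j_{NM}=\iota_N\iota_M^*$ form a soft inductive system with limit $\mathcal K$. In it, $\xi_N$ converges to $\xi$ exactly when $\|\xi_N-\iota_N\xi\|\to0$. A bounded sequence of operators is $jj$-convergent if it preserves convergence.

**Proposition 6.** *For real $F,G$, the groups $e^{isNH_0}$ and $e^{is(h_N(F)+J_N(G))}$ are $jj$-convergent to $e^{isH}$ and $e^{is(h(F)+J(G))}$.*

*Proof.* By the evolution theorem [LSW23, Thm. A], it suffices that the generators converge on sequences whose limits form a core for a self-adjoint limit operator. They converge on the sequences $B_N\Omega_0$. The polynomial vectors are a core for $H$, since they are invariant under $e^{isH}$. The operator $h(F)+J(G)$ is essentially self-adjoint on them by Nelson's commutator theorem [RS75, Thm. X.37], because by (W3) both it and its commutator with $H$ are $H$-bounded. $\square$

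Define spectral measures $\rho_a$ by $\|a(F)\Omega\|^2=\int|\hat F|^2d\rho_a$, where $\hat F(q)=\int F(y)e^{i(\omega t-kx)}dy$. By (W2), $\omega^2\rho_h=k^2\rho_J$.

**Definition 7.** A scaling limit is **regular** if $\rho_h$ and $\rho_J$ vanish on $\{\omega>v|k|\}$. It has **linear dispersion** if, for some $u\in(0,v)$, the measure $\rho_h$ is carried by
$$V=\{\omega\ge u|k|\}.$$

All limits have linear dispersion if the energy-momentum spectrum of the chain lies in $V$ near the origin. Regularity needs no hypothesis.

**Proposition 8.** *There is a set of scales of logarithmic density one along which all scaling limits are regular. If the two-point functions converge as $N\to\infty$, then all scaling limits are regular.*

*Proof.* Average the lattice correlation functions over $N\in[1,M]$ with the measure $dN/(N\log M)$, and take any limit point as $M\to\infty$. The resulting theory satisfies (W1)–(W3) and is dilation invariant.

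In this theory, $w(y)=\langle[a(0),a(y)]\rangle$ is odd, homogeneous of degree $-4$, and supported in $|x|\le v|t|$. Its Fourier transform $\hat w$ equals $\rho_a$ for $\omega>0$. By (M1) of the appendix, every covector $(\zeta_\omega,\zeta_k)$ in the analytic wave front set of $\hat w$ satisfies $|\zeta_k|\le v|\zeta_\omega|$. By Euler's equation and (M4), it also satisfies $\omega\zeta_\omega+k\zeta_k=0$. Hence $\rho_a$ has a real analytic density on $\{\omega>v|k|\}$.

The moment $\int x^nw(t,x)\,dx$ is homogeneous of degree $n-3$ and has parity $(-1)^{n-3}$. For $n\ge3$ it is therefore a multiple of $t^{n-3}$, whose Fourier transform is supported at $\omega=0$. So all $k$-derivatives of order at least three of the density vanish at $k=0$. The density is thus a nonnegative homogeneous quadratic polynomial.

Letting $\alpha$ tend to a delta function in (W3) gives
$$\int|\hat f(k)|^2(1+\omega)^{-1}d\rho_h<\infty.$$
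This forces the polynomial for $h$ to vanish. The one for $J$ vanishes because $\omega^2\rho_h=k^2\rho_J$.

Choose $F_n$ such that the $\hat F_n$ are dense in $C_c^\infty(\{\omega>v|k|\})$. We have shown that
$$\sum_n2^{-n}\min\big(1,\|h_N(F_n)\Omega_0\|^2+\|J_N(F_n)\Omega_0\|^2\big)$$
has logarithmic mean zero. It therefore tends to zero along a set of logarithmic density one. If it has a limit, that limit is zero. $\square$

## 4 Currents

In a regular limit with linear dispersion, $\rho_h$ and $\rho_J$ are carried by $S=S_+\cup S_-$, where
$$S_\pm=\{\pm k\ge0,\ u|k|\le\omega\le v|k|\}.$$
The corresponding sets of trajectories are $\Gamma_\pm=\{x=\pm st:\ u\le s\le v\}$. Put $E_\pm=E(\{\pm k>0\})$ and $E_0=E(\{0\})$. Our aim is to show that commutators propagate only along $\Gamma_+$ and $\Gamma_-$. For this we need a class of fields that is closed under commutators.

**Definition 9.** A **system of currents** is a family of Hermitian, translation covariant Wightman fields $a$ with a cyclic vacuum and with integer dimensions $\Delta_a$. We require (W1), property (W4) for the fields $\lambda^{\Delta_a}a(\lambda y)$, and $a(F)\Omega\in E(S)\mathcal K$.

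**Lemma 10.** *Let $X,Y$ be local polynomials.*

1. *If $X\Omega,Y\Omega\in E(S)\mathcal K$, then $[X,Y]\Omega\in E(S)\mathcal K$.*
2. *If $X\Omega\in E(S_+)\mathcal K$ and $Y\Omega\in E(S_-)\mathcal K$, then $[X,Y]\Omega=0$.*

*Proof.* Let $X(y)$ be the translate of $X$, and fix $\xi\in\mathcal K$. Since $\mathcal S$ is nuclear, we can disintegrate over the total momentum:
$$\langle\xi,E(dQ)[X(y),Y]\Omega\rangle=w_Q(y)\,\langle\xi,E(dQ)\xi\rangle,\qquad w_Q\in\mathcal S'.$$
Testing with countably many functions shows two things for almost every $Q$. First, $w_Q$ vanishes for $|x|>v|t|+r$, with some fixed $r$. Second, $\hat w_Q$ is supported in $\Sigma_X\cup(Q-\Sigma_Y)$, where $\Sigma_X$ denotes the spectral support of $X\Omega$. Put
$$Z_\pm=S_\pm\cup(Q-S_\mp).$$
On every nonempty closed subset of $Z_+$, the function $k$ attains a minimum. On every such subset of $Z_-$, it attains a maximum.

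(2): The support of $\hat w_Q$ lies in $Z_+$, so it is empty by Lemma 18(1).

(1): Let $Q\notin S$. Near $0$ the support lies in $V$, and near $Q$ it lies in $Q-V$. By Lemma 18(1), it contains neither $0$ nor $Q$. Since $S_\pm$ are convex cones, $Z_+\cap Z_-=\{0,Q\}$. The support thus splits into disjoint closed subsets of $Z_+$ and $Z_-$, and both are empty by Lemma 18(1). $\square$

By induction, every iterated commutator of currents maps $\Omega$ into $E(S)\mathcal K$. Write $\tilde a(q)$ for the Fourier component of $a$ that adds the energy-momentum $q$.

**Lemma 11.** *The spectrum of $(H,P)$ lies in $V$. On the support of $\tilde a_1(q_1)\cdots\tilde a_n(q_n)\Omega$ one has*
$$\sum|k_i|\le C_n\sum|\omega_i|\qquad\text{and}\qquad\sum|\omega_i|\le C_n\sum|k_i|.$$

*Proof.* We show by induction on $n$ that a product of $n$ iterated commutators, applied to $\Omega$, has total momentum in $V$. Outside $V$, the induction hypothesis allows us to permute the factors. Each factor can then act directly on $\Omega$, so its momentum lies in $S$. The total momentum therefore lies in the convex cone $V$, and the product vanishes outside $V$.

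Applying this to the partial sums $q_i+\dots+q_n$ gives the first inequality. For the second, commute $\tilde a_i$ to the right. Each resulting term ends with an iterated commutator of $\tilde a_i$ with some later factors. Hence $q_i+\sum_{l\in I}q_l\in S$ for some $I\subset\{i+1,\dots,n\}$, and so
$$|\omega_i|\le v\sum_l|k_l|+\sum_{l>i}|\omega_l|.\qquad\square$$

The spectrum condition gives the Reeh–Schlieder theorem [SW64]: $\Omega$ is cyclic for the polynomials of any open set. In particular, **a local field that annihilates $\Omega$ is zero**. We use this repeatedly to turn vector identities into operator identities.

The inequalities show that currents can be restricted, as operators on $\mathcal D$, to lines $t=\mathrm{const}$ and to lines $x=\mathrm{const}$. Indeed, the Fourier transforms of the singular test functions agree with Schwartz functions near the relevant supports. Moreover, $a_1(t_1,f_1)\cdots a_n(t_n,f_n)\Omega$ is entire in the times if all $\hat f_i$ have compact support.

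Equal-time commutators are supported on the diagonal. So
$$i[a(t,f),b(t,g)]=\sum_m\frac1{m!}\,(a_{(m)}b)(t,f^{(m)}g)\tag{5}$$
is a finite sum, where
$$(a_{(m)}b)(t,x)=i\int(x'-x)^m[a(t,x'),b(t,x)]\,dx'.$$
The integral can be cut off at any distance from $x$. Hence $a_{(m)}b$ is local and satisfies (W4) with dimension $\Delta_a+\Delta_b-m-1$. By Lemma 10, it is again a current. We may therefore assume that our system is closed under these products, under $\partial_t$ and $\partial_x$, and under real linear combinations of fields of equal dimension.

**Lemma 12.** *Let $\xi\in\mathcal D$ be translation invariant, and let $D=\Delta_a+\Delta_b$. There is a finite complex measure $\nu$ on $\{u\le|s|\le v\}$, which vanishes if $D\le0$, such that*
$$\langle\xi,[a(t,x),b(0)]\Omega\rangle=\iint k^{D-1}e^{ik(st-x)}\,dk\,\nu(ds).\tag{6}$$
*Currents of negative dimension vanish, and those of dimension zero are constant and central. If $\Delta_a>0$, then $E_0a(F)\Omega=0$ and*
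$$\|a(0,f)\Omega\|^2\le C\int|k|^{2\Delta_a-1}|\hat f(k)|^2dk.\tag{7}$$

*Proof.* The left side of (6) is the Fourier transform of a tempered complex measure $\sigma$ on $S\cup-S$. Its $n$-th time derivative at $t=0$ is supported at $x=0$. By (W4), that derivative is a multiple of $\delta^{(n+D-1)}$, and it is zero if $n+D\le0$.

So the $k$-marginal of $\omega^n\sigma$ is a multiple of $k^{n+D-1}dk$. In particular, $\sigma$ has no atom at the origin. By the Weierstrass theorem in the variable $s=\omega/k$, we get $\sigma=k^{D-1}dk\,\nu(ds)$. For $D\le0$, local finiteness forces $\nu=0$.

Taking $b=a$ and $\xi=\Omega$ determines $\rho_a$ away from the origin. By (W4), $\rho_a$ can have an atom at the origin only if $\Delta_a=0$. This gives the remaining claims. A constant field is central by locality. $\square$

In particular, a current of positive dimension vanishes if its time derivative does.

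Let $\mathfrak g$ be the complex Lie algebra spanned by the operators $a(0,f)$ with $f\in\mathcal S(\mathbb R)$. The vacuum expectation of the commutator is the sum of a right-moving and a left-moving part,
$$\sigma_\pm(X,Y)=\langle X^*\Omega,E_\pm Y\Omega\rangle-\langle Y^*\Omega,E_\pm X\Omega\rangle .$$
The sum is a cocycle by the Jacobi identity. The central step of the paper is that each part is a cocycle by itself.

**Proposition 13.** *For $X,Y,Z\in\mathfrak g$,*
$$\sigma_\pm([X,Y],Z)+\sigma_\pm([Y,Z],X)+\sigma_\pm([Z,X],Y)=0.\tag{8}$$

*Proof.* We treat $\sigma_+$. It is obtained from (6) by restricting $\nu$ to $s>0$, so it is local:
$$\sigma_+(a(0,f),b(0,g))=\gamma_{ab}\int f^{(\Delta_a+\Delta_b-1)}g\,dx .\tag{9}$$
It vanishes if either field has dimension zero. We may thus take $X=a_1(0,f_1)$, $Y=a_2(0,f_2)$ and $Z=a_3(0,f_3)$ with dimensions $\Delta_i\ge1$.

By (5) and (9), the left side of (8) has the form
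$$\sum_{l=0}^np_l\int f_1^{(l)}f_2^{(n-l)}f_3\,dx,\qquad n=\Delta_1+\Delta_2+\Delta_3-2.\tag{10}$$
Its symbol $p=\sum_lp_lk_1^lk_2^{n-l}$ is a polynomial of degree $n$ on the plane $k_1+k_2+k_3=0$. We claim that $k_1^{\Delta_1}$ divides $p$.

Let $f_2$ and $f_3$ have compact support. Then so does $\psi(x)=\langle[a_1(0,x),YZ]\rangle$, and $\hat\psi$ is entire. By (7) and the Cauchy–Schwarz inequality,
$$\int|k|^{1-2\Delta_1}|\hat\psi(k)|^2dk<\infty.$$
So $\hat\psi$ vanishes to order $\Delta_1$ at zero. For $f_1=x^m$ with $m<\Delta_1$, this means
$$\langle[X,Y]Z\rangle+\langle Y[X,Z]\rangle=0,\tag{11}$$
where the commutators are given by (5). For this $f_1$, the middle term of (8) vanishes, since by (9) it involves at least $\Delta_1$ derivatives of $x^m$. Both statements extend by continuity to Schwartz functions $f_2,f_3$.

Now take $0\ne\hat f_3\in C_c^\infty(0,\infty)$ and $f_2=\overline{f_3}$. Multiplication by a polynomial does not enlarge Fourier supports. Hence $Z$ and $[X,Z]$ add positive momentum, while $Y$ and $[X,Y]$ add negative momentum. The left side of (11) therefore equals $\sigma_+([X,Y],Z)+\sigma_+(Y,[X,Z])$.

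It follows that (10) vanishes for $f_1=x^m$. Since $\int f_2^{(n-m)}f_3\ne0$, the choices $m=0,1,\dots,\Delta_1-1$ successively give $p_0=\dots=p_{\Delta_1-1}=0$. This proves the claim.

By cyclic symmetry, $k_1^{\Delta_1}k_2^{\Delta_2}k_3^{\Delta_3}$ divides $p$. This product has degree $n+2$, so $p=0$. $\square$

**Proposition 14** (Huygens' principle). *The vector $E_\pm[a(y),b(y')]\Omega$ vanishes unless $y-y'\in\Gamma_\pm$. The commutator $[a(y),b(y')]$ vanishes unless $y-y'\in\Gamma_+\cup\Gamma_-$.*

*Proof.* Consider spatial test functions with compact Fourier support. Since $\mathfrak g$ contains all time derivatives, Taylor expansion extends (8) to $X=a(t,f)$ and $Y=b(t',g)$. It also shows that $[X,Y]\Omega\in\overline{\mathfrak g\Omega}$. Both facts persist after smearing in time.

Suppose that the energy-momentum transfers of $X$ and $Y$ avoid $S_+\cup-S_+$. Then the last two terms of (8) vanish, so $\sigma_+([X,Y],Z)=0$. If $Z$ adds negative momentum, this reads $\langle Z^*\Omega,E_+[X,Y]\Omega\rangle=0$. Such vectors $Z^*\Omega$ are dense in $E_+\overline{\mathfrak g\Omega}$. Thus $E_+[\tilde a(q),\tilde b(q')]\Omega$ is supported where $q$ or $q'$ lies in $S_+\cup-S_+$.

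Let $\xi$ have compact spectral support, and let $G$ be supported near $y'$. The Fourier transform of
$$y\mapsto\langle\xi,E_+[a(y),b(G)]\Omega\rangle$$
is then supported within bounded distance of $S_+\cup-S_+$, because $q+q'$ is bounded. By locality, this function vanishes in the left and right spacelike wedges. Lemma 18(2) proves the first claim for $E_+$, and the proof for $E_-$ is the same.

Finally, suppose that $\operatorname{supp}F-\operatorname{supp}G$ avoids $\Gamma_+\cup\Gamma_-$. By the first claim and Lemma 10, the vector $\xi=[a(F),b(G)]\Omega$ is translation invariant. The right side of (6) is supported in $\Gamma_+\cup\Gamma_-$, so $\|\xi\|^2=0$. $\square$

Currents are therefore local on the lines $x=\mathrm{const}$ as well. The analogue of (5) holds there with the products
$$(a_{[m]}b)(t,x)=i\int(t'-t)^m[a(t',x),b(t,x)]\,dt'.$$
For the same reasons as before, these are currents of dimension $\Delta_a+\Delta_b-m-1$. We add them to the system.

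## 5 Conformal symmetry

Fix $x$, and write $a(f)=\int f(t)a(t,x)\,dt$. Let $W_c$ be the vacuum correlation functions of a chiral stress tensor of central charge $c$. They have positive energy, are homogeneous, depend polynomially on $c$, and obey the commutation relations (12) below. They satisfy Wightman positivity only if the Virasoro vacuum module is unitary [LM76, FST89], and this requires $c\in\mathcal C$ [FQS86].

**Theorem 15.** *Consider a chain with an energy inequality, and a regular scaling limit with linear dispersion. There are local Hermitian fields $T_\pm$ and constant central fields $c_\pm$ with the following properties.*

1. *$J=T_+-T_-$, and $[T_+(y),T_-(y')]=0$ for all $y,y'$.*
2. *The Virasoro relations hold:*
$$i[T_\pm(f),T_\pm(g)]=T_\pm(f'g-fg')-\frac{c_\pm}{24\pi}\int f'''g\,dt.\tag{12}$$
3. *The pair $(c_+,c_-)$ has a compactly supported distribution $\mu$ in the vacuum, carried by $\mathcal C\times\mathcal C$, and*
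$$\Big\langle\prod_iT_+(f_i)\prod_lT_-(g_l)\Big\rangle=\int W_{c_+}(f_1,\dots,f_n)\,W_{c_-}(g_1,\dots,g_m)\,d\mu .$$
*If the vacuum is unique, then $c_\pm$ are numbers.*
4. *There is a positive measure $\mathsf c$ on $\{u\le|s|\le v\}$, of mass $\langle c_\pm\rangle$ on $\{\pm s>0\}$, such that*
$$\langle J(t,x)J(0,0)\rangle=\frac1{8\pi^2}\int\frac{\mathsf c(ds)}{(t-x/s-i0)^4}.$$

The statistics of the energy flow through a point are thus universal. With a unique vacuum, two numbers determine them to all orders. In particular, the coefficient of $1/(8\pi^2t^4)$ in the current autocorrelation is either zero or at least $\frac12$. Below $1$ it can only take the values $0,\frac12,\frac7{10},\frac45,\dots$

*Proof.* **Step 1: the commutator of a current of dimension two.** Let $\Delta_a=2$ and $O_m=a_{[m]}a$. By Lemma 12, $O_m=0$ for $m>3$, and $O_3$ is constant and central. Antisymmetry of the commutator gives
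$$2O_0(fg)+O_1((fg)')+\tfrac12O_2((fg)'')=O_2(f'g').$$
The left side depends only on $fg$. Taking $g=1$ near $\operatorname{supp}f$ shows that it vanishes identically. Hence $O_2=0$ and $O_0=\frac12\partial_tO_1$. With $a^\sharp=\frac12O_1$ we obtain
$$i[a(f),a(g)]=a^\sharp(f'g-fg')+\tfrac16O_3\int f'''g\,dt,\qquad\partial_ta^\sharp=a_{[0]}a.\tag{13}$$

**Step 2: the total energy flux.** We claim that every current $b$ of positive dimension satisfies
$$(J_{[0]}b)(G)\,\Omega=(E_+-E_-)\,(\partial_tb)(G)\,\Omega.\tag{14}$$
For compactly supported $G$, consider the vector-valued one-forms
$$iE_\pm[h\,dx-J\,dt,\ b(G)]\Omega.$$
They are closed by (W2) and supported in $\operatorname{supp}G+\Gamma_\pm$ by Proposition 14. So each has a primitive that is constant far to the left of its support, and also far to the right.

Integration along $t=0$ shows, by (W2), that the right value minus the left value is $E_\pm(\partial_tb)(G)\Omega$. A line $x=\mathrm{const}$, oriented toward the future, crosses $\Gamma_+$ from right to left and $\Gamma_-$ from left to right. Integration along it gives the $E_\pm$ components of (14). The $E_0$ components vanish by Lemma 12.

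**Step 3: the Virasoro fields.** By (13) and (14), $J^\sharp(F)\Omega=(E_+-E_-)J(F)\Omega$. Define
$$T_\pm=\tfrac12(J^\sharp\pm J).$$
Then $J=T_+-T_-$ and $T_\pm(F)\Omega=\pm E_\pm J(F)\Omega$. By Lemma 10(2), $T_+$ and $T_-$ commute. This proves (1).

Using (1) and (14), we find
$$(T_\pm)_{[0]}T_\pm=\pm J_{[0]}T_\pm=\partial_tT_\pm.$$
So $T_\pm^\sharp=T_\pm$, and (13) becomes (12) with $c_\pm=-4\pi\,(T_\pm)_{[3]}T_\pm$.

**Step 4: the correlation functions.** Let $\xi=p(c_+,c_-)\Omega$ for a polynomial $p$, and let $\hat f\in C_c^\infty(0,\infty)$. Then $T_\pm(\bar f)\xi=0$, and $T_\pm$ has zero expectation in $\xi$ by Lemma 12. So (12) gives
$$\frac{\langle\xi,c_\pm\xi\rangle}{48\pi^2}\int\omega^3|\hat f(\omega)|^2d\omega=\|T_\pm(f)\xi\|^2\le\|J(f)\xi\|^2.\tag{15}$$
The vector $J(f)\xi$ has spectral support in $S$. It therefore equals $J(F)\xi$ for a fixed Schwartz function $F$, and its norm is at most $C\|\xi\|$ by (W3). Thus $c_\pm$ are commuting bounded positive operators on the closure of these vectors $\xi$. Let $\mu$ be their joint spectral measure in $\Omega$.

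We prove the formula in (3) by induction on $n+m$, with an arbitrary factor $p(c_+,c_-)$ inserted on both sides. By (12) and the induction hypothesis, the difference of the two sides does not change when the factors are permuted. By positivity of the energy, its Fourier transform is then supported where all frequencies are nonnegative. The frequencies sum to zero, so the difference is a polynomial in the times. Letting $\lambda\to\infty$ in (W4) shows that it vanishes.

For every polynomial $B$ in one chiral field, we now have
$$\int|p(c_\pm)|^2\,W_{c_\pm}(B^*B)\,d\mu\ge0.$$
Since $p$ is arbitrary and $W_c$ is continuous in $c$, the functional $W_c$ is positive for every $c$ in the support of either marginal of $\mu$. Hence $c\in\mathcal C$, which completes (3).

By Lemma 12, $\rho_J=(48\pi^2)^{-1}\omega^3d\omega\,\mathsf c(ds)$ in the variables $\omega$ and $s=\omega/k$, for some positive measure $\mathsf c$. Equation (15) with $\xi=\Omega$ identifies its masses. This proves (4). $\square$

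## 6 Examples and Applications

### 6.1 Other local observables

The fields $T_\pm$ also act as a stress tensor on observables such as order parameters. Add finitely many local Hermitian observables to $h$ and $J$. Smear them as in (3), with arbitrary polynomially bounded normalization factors $Z_N$. Assume that the joint correlation functions converge along the chosen scales. By the Lieb–Robinson bound, the joint limit satisfies (W1) and (W2).

**Theorem 16.** *Suppose that the limit of $h$ and $J$ is regular, and that the joint limit satisfies $H\ge u|P|$. Then $T_\pm$ extend to local fields of the joint limit, and Theorem 15(1) and (2) remain valid there. Let $\phi$ be any of the limit fields, including $h$ and $J$.*

1. *$[T_\pm(y),\phi(y')]=0$ unless $y-y'\in\Gamma_\pm$. Hence there are finitely many local fields $L^\pm_n\phi$, $n\ge-1$, such that on each line $x=\mathrm{const}$*
$$i[T_\pm(f),\phi(g)]=\sum_{m\ge0}\frac1{m!}\,(L^\pm_{m-1}\phi)(f^{(m)}g).$$
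2. *$L^+_{-1}\phi+L^-_{-1}\phi=\partial_t\phi$.*
3. *The translation and dilation Ward identities hold for each chirality: for all local polynomials $B$ and $m=0,1$,*
$$\int t^m\langle[T_\pm(t,x),B]\rangle\,dt=0.$$
4. *If some $\phi$ is not constant, then $\mu\ne\delta_{(0,0)}$.*

*Proof.* The spectrum condition allows restriction to lines $x=\mathrm{const}$. So the formulas defining $J^\sharp$, $T_\pm$ and $c_\pm$ make sense on the larger domain. Local identities carry over by the Reeh–Schlieder theorem.

(1): Let $X=\phi(G)$ with $G$ supported near $y'$. Let $y_1$ lie to the left of $\operatorname{supp}G+\Gamma_+$, and let $B$ be a local polynomial located very far to the right. The function $y\mapsto\langle[T_+(y),B^*X]\rangle$ has Fourier support in $S_+\cup-S_+$ and vanishes in the left spacelike wedge of $G$.

By Lemma 18(2), it vanishes near $y_1$ once $\operatorname{supp}G$ is small enough. There it equals $\langle B\Omega,[T_+(y),X]\Omega\rangle$. The vectors $B\Omega$ are dense, so $[T_+(y),X]$ annihilates $\Omega$ and hence vanishes. The other three cases are symmetric.

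(2): Let $\xi$ have compact spectral support, and put $w_a(y)=i\langle\xi,[a(y),X]\Omega\rangle$. These are smooth, polynomially bounded functions with Fourier support in $\{u|k|\le|\omega|+C\}$. Define
$$m_\pm(x)=\int w_{T_\pm}(t,x)\,dt,\qquad e(x)=\lim_{t\to\infty}w_h(t,x).$$
By (1) and the continuity equation, the limit is reached at a time of order $1+|x|$. All three functions are determined by the frequencies near $\omega=0$. So they have compact Fourier support and are real analytic.

For large positive $x$, only $T_+$ contributes to $w_J$ at positive times. The continuity equation then gives $e=-m_+'$ there, and by analyticity everywhere. For large negative $x$, only $T_-$ contributes at positive times. Integrating the continuity equation over $[0,\infty)\times[-r,r]$ and using (W2), we get for all large $r$
$$\langle\xi,i[H,X]\Omega\rangle=\int_{-r}^re\,dx+m_+(r)+m_-(-r)=(m_++m_-)(-r).$$
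By analyticity, $m_++m_-$ has this value at every $x$. This proves (2).

(3): By (1), $t\mapsto\langle[T_\pm(t,x),B]\rangle$ has compact support. Also $\|T_\pm(f)\Omega\|^2\le C\int|\omega|^3|\hat f|^2$. As in the proof of (11), the Fourier transform vanishes to second order at zero.

(4): If $\mu=\delta_{(0,0)}$, then $T_\pm$ annihilate $\Omega$ and so vanish. By (2), $H=0$, and hence $P=0$. $\square$

We do not claim the Ward identity with $m=2$ for general fields. It is sensitive to the choice of energy density. Adding the gradient of a conserved charge density to $h$ shifts $T_\pm$ by the derivative of a current of dimension one, which can spoil that identity and change $c_\pm$.

### 6.2 Lorentz invariance and the Koo–Saleur formula

Theorem 15 does not assert Lorentz invariance, and it cannot. Two decoupled critical chains with different velocities together form a reflection positive chain. But the presence of several velocities is the only obstruction, and it is visible in the two-point function.

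**Corollary 17.** *Suppose that $\mathsf c$ is carried by two points $v_+>0>-v_-$. Then $T_\pm$ depends only on $t\mp x/v_\pm$, and $h=T_+/v_++T_-/v_-$. For real $F$, the lattice unitaries*
$$\exp\Big(\frac{iv_\pm}{v_++v_-}\big(v_\mp h_N(F)\pm J_N(F)\big)\Big)$$
*are $jj$-convergent to the conformal transformations $e^{iT_\pm(f)}$, where $f(t)=\int F(t\pm x/v_\pm,x)\,dx$.*

*Proof.* The local field $(\partial_t\pm v_\pm\partial_x)T_\pm$ annihilates $\Omega$, so it vanishes. By the continuity equation, $h-T_+/v_+-T_-/v_-$ then has zero time derivative, so it vanishes too. Solve for $T_\pm$ and apply Proposition 6. $\square$

This is the formula of Koo and Saleur [KS94], in infinite volume and with time smearing.

### 6.3 Models

The following chains have the form (2), for every spin or number of states. The real parameters $D$ and $\Gamma$ are arbitrary.

- **Heisenberg and XXZ antiferromagnets** with anisotropy $\Delta\ge0$ and a single-ion term. After rotating every second spin by $\pi$ about the $y$-axis, take $(B^a)=(S^x,S^y,\sqrt\Delta\,S^z)$ and $A=D(S^z)^2$.
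- **Ising and Blume–Capel chains**, including their tricritical points. Take $B=S^z$ and $A=D(S^z)^2-\Gamma S^x$.
- **Clock chains.** With clock and shift matrices $Z$ and $X$, take $(B^a)=(Z,Z^*)$ and $A=-\Gamma(X+X^*)$. Including all powers of $Z$ and $X$ gives the Potts chains.

Ladders of these models are covered as well, since a rung can be treated as one site.

## 7 Comparison with the literature

We compare our results with three lines of work: conformal invariance of particular lattice models, energy inequalities, and arguments that lead from scale invariance to conformal invariance.

For free fermions, convergence of the Koo–Saleur generators was proved by Zini and Wang [ZW18] and by Osborne and Stottmeister [OS23]. Constructive renormalization controls weak perturbations of free fermions [GGM12, BFM14]. Recent work establishes conformally invariant limits of the six-vertex and planar random-cluster models [DKLM26, ADHLM26, OAI26], which are exactly solvable. These results identify the limit, which Theorem A does not. They depend on special structure or on a small parameter. To our knowledge, neither the Virasoro algebra nor the quantization of the central charge had been derived for a general class of chains at arbitrary coupling.

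Inequality (1) is a lattice version of the quantum energy inequality of Flanagan [Fla97] and of Fewster and Hollands [FH05]. They deduce it from conformal symmetry, whereas we argue in the opposite direction. Its proof is a variant of the chessboard estimate [FILS78]. Lieb and Nachtergaele [LN95] used reflection positivity to compare ground state energies with inhomogeneous couplings in their work on the Peierls instability. The construction of fields from energy bounds goes back to Glimm and Jaffe.

In the continuum, Lüscher and Mack [LM76] derive the Virasoro algebra from Poincaré and dilation invariance. Step 1 of the proof of Theorem 15 is their computation. The work closest to ours is that of Sibiryakov [Sib14], who drops Lorentz invariance. He assumes scale invariance, a full energy-momentum tensor, a dilation current and a discrete spectrum of dimensions. He then argues, at a physical level of rigor, that the theory splits into finitely many conformal theories. The observation in Proposition 8 that the spectral density must be a quadratic polynomial is his. We do not use his passage to operator identities through thermal states, and we do not claim that there are finitely many velocities. Interacting chiral models without Lorentz symmetry [LSY19] suggest caution on that point, and they are one reason to formulate the result on the time axis.

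Lemma 10 is in the spirit of the support theorems of Greenberg and Robinson [Gre62, Rob62]. Lemma 18(2) is a form of Borchers' double cone theorem [Bor61].

## A Analytic wave front sets

We use four facts about the analytic wave front set $WF_A(w)$ of a distribution $w$. They are Lemma 8.4.17 and Theorems 8.5.6, 9.6.6 and 8.6.1 of [Hör90].

- **(M1)** If $w$ is tempered, all covectors in $WF_A(w)$ lie in the limit cone at infinity of $\operatorname{supp}\hat w$.
- **(M2)** Suppose that a real analytic function $\theta$, restricted to $\operatorname{supp}w$, has a local extremum at $z$, and that $d\theta(z)\ne0$. Then $(z,\pm d\theta(z))\in WF_A(w)$.
- **(M3)** (Kashiwara's watermelon theorem.) In the situation of (M2) with $\theta$ linear, $(z,\zeta)\in WF_A(w)$ implies $(z,\zeta+r\,d\theta)\in WF_A(w)$ for all real $r$ such that $\zeta+r\,d\theta\ne0$.
- **(M4)** If a differential operator with analytic coefficients annihilates $w$, then $WF_A(w)$ lies in its characteristic set.

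**Lemma 18.** *Let $w\in\mathcal S'(\mathbb R^2)$.*

1. *Suppose that $w$ vanishes for $|x|>v|t|+r$. Then $k$ has no local extremum on $\operatorname{supp}\hat w$. Moreover, $\operatorname{supp}\hat w$ has no point $q$ near which it is contained in $q+V$ or in $q-V$.*
2. *Suppose that $\operatorname{supp}\hat w$ lies within bounded distance of $S_+\cup-S_+$. If $w$ vanishes on one of the wedges $\{\pm x>v|t|\}$, then it vanishes on the component of $\mathbb R^2\setminus\Gamma_+$ that contains this wedge. The same holds for translates, and with $S_-,\Gamma_-$ in place of $S_+,\Gamma_+$.*

*Proof.* (1): By (M1), $WF_A(\hat w)$ contains no multiple of $dk$. The first claim follows from (M2). At a point $q$ as in the second claim, both $\omega$ and $\omega-uk$ have a local extremum on the support. Then (M2) puts $d\omega-u\,dk$ into $WF_A(\hat w)$, and (M3) with $\theta=\omega$ puts $-u\,dk$ there. This is a contradiction.

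(2): By symmetry, it suffices to treat the left wedge. In the coordinates $\alpha=ut-x$ and $\beta=vt-x$, the component in question is the open positive quadrant, and the wedge contains its diagonal. By (M1), the $d\alpha$ and $d\beta$ components of a covector in $WF_A(w)$ never have opposite signs.

Every point of the quadrant lies in an open square whose closed diagonal is contained in the diagonal of the quadrant. Rescale this square to $(0,1)^2$, and put $\theta=\log(\log\beta/\log\alpha)$. Since $w$ vanishes near the closed diagonal, $|\theta|$ is positive and proper on the part of $\operatorname{supp}w$ inside the square. If that part were nonempty, $|\theta|$ would attain a minimum on it. But $\partial_\alpha\theta\,\partial_\beta\theta<0$, which contradicts (M2). $\square$
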